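\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newenvironment{problem}[1]{\begin{trivlist}\item[\hskip\labelsep{\bfseries Problem #1.}]}{\end{trivlist}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hone}{\mathcal{H}^1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Weil--Petersson curves and the medial axis]{Weil--Petersson Curves and the Energy of the Medial Axis}
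\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The medial axis of a planar domain, together with its radius function, carries a M\"obius invariant length measure. We prove that a Jordan curve is a Weil--Petersson curve if and only if this measure has finite energy with respect to an explicit logarithmic kernel. This answers a question of Mumford. Only one side of the curve is used, and no regularity is assumed. For every bounded simply connected domain the energy is comparable, with absolute constants, to the squared $L^2$ norm of the Schwarzian derivative of the Riemann map. Near the circle it agrees with the Loewner energy to leading order. We also describe the other integrable classes and the asymptotically conformal curves by their medial axes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The \emph{medial axis} of a planar domain is the set of centers of inscribed disks which touch the boundary at least twice. It was introduced by Blum \cite{blum} and has become a standard way of encoding a shape. Sharon and Mumford \cite{sm} proposed a quite different encoding, in which a shape is a point of the universal Teichm\"uller space and shapes are compared in the Weil--Petersson metric. The completion of the smooth curves in this metric consists of the \emph{Weil--Petersson curves}. By the work of Cui \cite{cui} and of Takhtajan and Teo \cite{tt}, these are the quasicircles for which the Schwarzian derivative of the Riemann map is square integrable in the hyperbolic metric.

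Many other descriptions of this class are known. Shen \cite{shen} characterized its welding homeomorphisms, and Wang \cite{wang} identified it with the curves of finite Loewner energy. Bishop \cite{bishop} found a long list of geometric criteria, involving $\beta$-numbers, the M\"obius energy, the thickness of the hyperbolic convex hull and minimal surfaces. For related recent work see \cite{mw,sww}. Among the questions at the end of \cite{bishop} is the following one, attributed to Mumford.

\begin{problem}{A}
Can Weil--Petersson curves be characterized in terms of the medial axis?
\end{problem}

Here the radii of the disks are part of the data, since a segment is the medial axis of curves both inside and outside the class. Bishop gives a criterion for chord-arc curves in terms of the segments joining the points of the domain to their nearest boundary points, and he asks for a criterion stated on the axis itself. One difficulty is that the axis is very unstable. An arbitrarily small bump on the boundary can create a long branch, and the axis of a rough curve can have infinitely many of them.

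The same object is familiar in hyperbolic geometry. The hemispheres over the medial disks support a boundary component of the convex hull of the complement, and the axis is dual to the bending lamination of this surface, see \cite{em,bishop2}. The disks also define a conformal metric, due to Thurston and to Kulkarni and Pinkall \cite{kp}. There are several comparisons of these objects with the Schwarzian derivative. Anderson \cite{anderson} bounded this metric by the supremum norm of the Schwarzian. Bridgeman, Brock and Bromberg \cite{bbb} used his bound to control the length of the bending lamination on a closed surface, and Bridgeman and Tee \cite{bt} bounded the local amount of bending by the same norm. In the other direction, Bridgeman and Bromberg \cite{bb} bounded the $L^2$ norm of the Schwarzian on a closed surface by the length of the lamination. Dumas \cite{dumas} studied the Schwarzian of a grafted surface through the ratio of the Thurston metric to the hyperbolic metric, and this ratio is our main tool as well. These estimates do not decide Problem A. The supremum norm does not detect the Weil--Petersson class, and every nonzero measured lamination of the disk has infinite length.

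In this work we answer Problem A by means of an explicit double integral over the axis. It is finite exactly for the Weil--Petersson curves. The curve is not assumed to be chord-arc, rectifiable, or even a quasicircle, and the constants in our estimates are absolute. The kernel comes from Riera's formula \cite{riera} for the Weil--Petersson pairing of the gradients of two geodesic length functions. That formula concerns tangent vectors to Teichm\"uller space. We evaluate the same kernel on the contact points of an arbitrary curve, and show that it still measures the size of the Schwarzian.

\subsection{Mathematical Formulation}

Let $\Om\subset\C$ be a bounded simply connected domain with boundary $\G$. We write $D(x,t)$ for open Euclidean disks. For $p\in\Om$ set
\[
r(p)=\dist(p,\G),\qquad D_p=D(p,r(p)),\qquad \Pi(p)=\G\cap\partial D_p .
\]
The medial axis is $M=\{p\in\Om:\#\Pi(p)\ge2\}$. It is the set where the convex function $|p|^2-r(p)^2$ fails to be differentiable in $\Om$, so it is covered by countably many Lipschitz curves \cite{zajicek}. Let $M_2$ be the set of $p\in M$ with exactly two contact points, which we call $p^+$ and $p^-$ in either order. We will see that $M\setminus M_2$ is countable.

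At $\Hone$-almost every $p\in M$ there is a unit tangent $\tau\in\C$, and $r$ has a derivative $\dot r$ along $M$ in the direction $\tau$. If $x\in\Pi(p)$, the function $|\cdot-x|-r$ has a minimum at $p$, and hence $\langle p-x,\tau\rangle=r\dot r$. The contact points can therefore be read off from the axis:
\begin{equation}\label{contact}
p^\pm=p+r\left(-\dot r\pm i\sqrt{1-\dot r^2}\right)\tau .
\end{equation}
We equip $M$ with the measure
\begin{equation}\label{theta}
d\theta=\frac{\sqrt{1-\dot r^2}}{r}\,d\Hone=\frac{|p^+-p^-|}{2r^2}\,d\Hone .
\end{equation}
This is the length of the graph of $r|_M$ in the Lorentzian metric $(|dp|^2-dr^2)/r^2$, which measures the angle between neighboring circles. In particular it is M\"obius invariant. For $p,q\in M_2$ define the product of cross-ratios
\begin{equation}\label{sigma}
\sigma(p,q)=\frac{4\,|p^+-q^+|\,|p^+-q^-|\,|p^--q^+|\,|p^--q^-|}{|p^+-p^-|^2\,|q^+-q^-|^2}.
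\end{equation}
The \emph{energy of the medial axis} is
\begin{equation}\label{energy}
E(\Om)=\frac4{\pi^2}\int_M\int_M\K\big(\sigma(p,q)\big)\,d\theta(p)\,d\theta(q),
\end{equation}
where
\[
\K(\sigma)=\sqrt{1+\sigma}\,\arsinh\frac1{\sqrt\sigma}-1,\qquad \K(0)=\infty .
\]
The kernel is bounded above and below by constant multiples of $\log(1+1/\sigma)$. Its exact form matters only in Section \ref{sec:limit}. By \eqref{contact} and \eqref{theta}, $E$ is an explicit expression in $M$ and $r|_M$.

On the conformal side, let $f:\D\to\Om$ be a Riemann map and let $S_f$ be its Schwarzian derivative. Define two functions on $\Om$ by
\[
H(f(\zeta))=\tfrac12(1-|\zeta|^2)|f'(\zeta)|,\qquad s(f(\zeta))=\tfrac14(1-|\zeta|^2)^2|S_f(\zeta)| .
\]
Neither depends on the choice of $f$. The hyperbolic metric of $\Om$ is $|dz|/H$. We denote its distance by $d$, its balls by $B(z,t)$, its area by $d\alpha=H^{-2}dA$, and the norm of $L^k(d\alpha)$ by $\|\cdot\|_k$. A Jordan curve $\G$ is Weil--Petersson if it is a quasicircle and $\|s\|_2<\infty$.

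Our main result, Theorem \ref{main}, states that
\[
C^{-1}\|s\|_2^2\le E(\Om)\le C\|s\|_2^2
\]
with an absolute constant $C$, and that a Jordan curve is Weil--Petersson if and only if $E(\Om)<\infty$. In Section \ref{sec:geom} we identify $\theta$ with the source term in an equation for the ratio of the Kulkarni--Pinkall metric to the hyperbolic metric, and we compare this ratio with $s$. The main theorem is proved in Section \ref{sec:main}, together with its $L^k$ analogue and an application to pruning. In Section \ref{sec:limit} we show that $E(\Om)/\|s\|_2^2\to4/\pi$ as $\Om$ approaches a disk. Throughout, $\lesssim$ and $\simeq$ denote inequalities up to absolute constants, unless a dependence is indicated.

\section{Geometric properties of $M$ and $\Om$}\label{sec:geom}

We will use the following standard facts.
\begin{itemize}
\item[(a)] By Koebe's theorem, $r/2\le H\le 2r$. If $d(z,w)\le2$, then $r(w)\simeq r(z)$ and $|z-w|\lesssim r(z)$.
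\item[(b)] If $\kappa>1$, then $\int e^{-\kappa d(z,w)}\,d\alpha(w)$ is finite and independent of $z$. Hence the kernel $e^{-\kappa d}$ defines a bounded operator on $L^k(d\alpha)$ for $1\le k\le\infty$.
\item[(c)] Since $S_f$ is holomorphic, $s(z)\lesssim\int_{B(z,1)}s\,d\alpha$.
\end{itemize}

\subsection{The best inscribed disk}

For $p\in\Om$ set
\[
h_p(z)=\frac{r(p)^2-|z-p|^2}{2r(p)},\qquad h(z)=\sup_{p\in\Om}h_p(z).
\]
Then $|dz|/h_p$ is the hyperbolic metric of $D_p$, and $|dz|/h$ is the Kulkarni--Pinkall metric of $\Om$. The first lemma is known from \cite{kp}. We include a short proof.

\begin{lemma}\label{KP}
\begin{enumerate}
\item $r/2\le h\le r$ in $\Om$.
\item For each $z\in\Om$ the supremum defining $h(z)$ is attained at a unique point $P(z)$. We have $P(z)=p$ if and only if $z$ lies in the hyperbolic convex hull of $\Pi(p)$ in $D_p$.
\item $h\in C^{1,1}_{\mathrm{loc}}(\Om)$ and $P$ is locally Lipschitz. With $R=r\circ P$,
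\begin{equation}\label{PR}
P=z+R\,\nabla h,\qquad R\,(1-|\nabla h|^2)=2h .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $h_z(z)=r(z)/2$, and $h_p(z)\le r(p)-|z-p|\le r(z)$ for $z\in D_p$.

(2) Let $T(x)=1/(x-z)$ and $K=T(\widehat\C\setminus\Om)$. The map $T$ carries the disks $D(c,t)\subset\Om$ containing $z$ to the complements of the closed disks $\Delta\supset K$, and the radius of $\Delta$ is $t/(t^2-|z-c|^2)$. So we are looking for the smallest closed disk containing $K$, whose radius is $1/(2h(z))$. This disk is unique. It is characterized by the property that its center lies in the convex hull of $K\cap\partial\Delta$. As the Klein model shows, it makes no difference here whether the hull is Euclidean or hyperbolic. Reflection in $\partial\Delta$ takes the center to $\infty=T(z)$, and the assertion follows.

(3) Fix $z_0\in\Om$. For a probability measure $\mu$ on $\G$, the variance of $x\mapsto 1/(x-z)$ is
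\[
V(z)=\frac12\iint\frac{|x-y|^2}{|x-z|^2|y-z|^2}\,d\mu(x)\,d\mu(y).
\]
It is at most the squared radius of the smallest enclosing disk, so $V\le1/(4h^2)$. By the characterization in (2), we can choose $\mu$ on $\Pi(P(z_0))$ so that equality holds at $z_0$. Then
\[
h_{P(z_0)}\le h\le\tfrac12V^{-1/2},\qquad\text{with equality at }z_0 .
\]
We have $R(z_0)\ge2h(z_0)\ge r(z_0)$ and $|\nabla^jV|\lesssim V/r^j$ for $j=1,2$. Thus both outer functions have second derivatives of size $O(1/r(z_0))$ on $D(z_0,r(z_0)/2)$. Since $z_0$ is arbitrary, $h\in C^{1,1}_{\mathrm{loc}}$. The relations \eqref{PR} follow from $\nabla h(z)=\nabla h_{P(z)}(z)$, and they show that $R$ and $P$ are locally Lipschitz.
\end{proof}

It follows that $M=P(\Om)$. The fibers of $P$ over $M\setminus M_2$ are disjoint and have interior points, so $M\setminus M_2$ is countable. For $p\in M_2$ the fiber
\[
\ell_p=P^{-1}(p)
\]
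is the hyperbolic geodesic of $D_p$ joining $p^+$ to $p^-$. We call it a \emph{leaf}, and we denote by $m_p$ the measure $|dz|/h$ on $\ell_p$. A hyperbolic arclength parameter on this geodesic is $\log(|z-p^+|/|z-p^-|)$. Therefore
\begin{equation}\label{hleaf}
h(z)=\frac{|z-p^+|\,|z-p^-|}{|p^+-p^-|},\qquad z\in\ell_p .
\end{equation}
A leaf is a segment or a circular arc shorter than a semicircle. So the larger of the two numbers $|z-p^\pm|$ lies between $|p^+-p^-|/2$ and $|p^+-p^-|$, and
\begin{equation}\label{hdist}
h(z)\le\dist(z,\Pi(p))\le2h(z),\qquad h(z)\le|p^+-p^-|,\qquad z\in\ell_p .
\end{equation}

We record two consequences. First, suppose $0<t\le|p^+-p^-|$ and $a\in\Pi(p)$. The arc $\ell_p(a,t)=\{z\in\ell_p: t/4\le|z-a|\le t/2\}$ satisfies
\begin{equation}\label{subarc}
t/8\le h\le t/2\ \text{ on }\ell_p(a,t),\qquad m_p(\ell_p(a,t))\ge1/2 .
\end{equation}
Second, the part of a circle or a line inside a disk of radius $t$ has length at most $2\pi t$. By (a) and Lemma \ref{KP}(1), this gives
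\begin{equation}\label{leafball}
m_p(B(z,2))\lesssim1\qquad\text{for all }z\in\Om .
\end{equation}

\subsection{The measure $\theta$ and the curvature of the metric}

We spread $\theta$ along the leaves to obtain a measure on $\Om$, and we also introduce the ratio of the two metrics:
\[
m=\int_{M_2}m_p\,d\theta(p),\qquad u=\log\frac Hh .
\]
By the Schwarz lemma, (a) and Lemma \ref{KP}(1), we have $0\le u\le\log4$.

For a finite union of disks, the next proposition expresses the well-known fact that the Thurston metric is flat on the crescents filled by leaves and hyperbolic elsewhere. The coarea formula gives it for every $\Om$ without approximation.

\begin{proposition}\label{curv}
There is a function $\beta\ge0$ in $L^\infty_{\mathrm{loc}}(\Om)$, vanishing off the union of the leaves, such that almost everywhere
\begin{equation}\label{hess}
\nabla^2h=-R^{-1}I+\beta\,n\otimes n ,
\end{equation}
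where $n$ is a unit normal to the leaf through the point. Moreover $dm=\beta h^{-1}dA$, and
\begin{equation}\label{pde}
\left(-H^2\Delta u+e^{2u}-1\right)d\alpha=dm .
\end{equation}
\end{proposition}

\begin{proof}
Let $\nabla h$ be differentiable at $z$, and set $p=P(z)$. The function $h-h_p$ has a minimum at $z$, so its Hessian $Q=\nabla^2h+R^{-1}I$ at $z$ is nonnegative. The gradient of $h-h_p$ vanishes on the whole fiber $P^{-1}(p)$. Hence $Q=0$ almost everywhere on the countably many fibers over $M\setminus M_2$. If $p\in M_2$, then $Q$ annihilates the tangent of $\ell_p$. This proves \eqref{hess}.

Now let $p\in M_2$ and $\xi=\nabla h(z)=(p-z)/R$. Differentiating \eqref{PR} gives
\[
DP=RQ+\xi\otimes\nabla R,\qquad(1-|\xi|^2)\nabla R=2RQ\xi .
\]
With $\kappa=2\langle\xi,n\rangle/(1-|\xi|^2)$ we get $DP=R\beta\,(n+\kappa\xi)\otimes n$. Since
\[
|n+\kappa\xi|^2=1+\kappa^2(1-|\xi|^2)+\kappa^2|\xi|^2=1+\kappa^2,
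\]
the norm of $DP$ is $R\beta\sqrt{1+\kappa^2}$.

The circle through $z$ with center $z+tn$ is orthogonal to $\partial D_p$ when $|z+tn-p|^2=t^2+R^2$, that is, when $t=-R/\kappa$. So $\ell_p$ has radius $R/|\kappa|$, and it is a diameter of $D_p$ if $\kappa=0$. In both cases its chord has length $|p^+-p^-|=2R/\sqrt{1+\kappa^2}$. We conclude that
\[
\frac{|p^+-p^-|}{2R^2}\,|DP|=\beta .
\]
The map $P$ is locally Lipschitz and takes values in the countably rectifiable set $M$. The coarea formula \cite[3.2.22]{federer} and \eqref{theta} thus give, for every Borel function $\psi\ge0$,
\[
\int_\Om\psi\,\frac\beta h\,dA=\int_{M_2}\left(\int_{\ell_p}\frac\psi h\,|dz|\right)d\theta(p)=\int_\Om\psi\,dm .
\]

Finally, \eqref{PR} and \eqref{hess} yield $h\Delta h-|\nabla h|^2=h\beta-1$, that is, $\Delta\log h=\beta/h-h^{-2}$. Subtracting this from $\Delta\log H=-H^{-2}$ gives \eqref{pde}.
\end{proof}

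Let $G(z,w)$ be the Green function of $-H^2\Delta+2$ with respect to $d\alpha$. It is a positive function of $d(z,w)$ with a logarithmic singularity. Both $G$ and its hyperbolic gradient are $O(e^{-2d})$ at infinity, and $\int G(z,w)\,d\alpha(w)=1/2$. We multiply \eqref{pde} by $G(z,\cdot)$ and a radial cutoff supported in $B(z,t)$, and integrate by parts. Since $u$ is bounded, the terms containing derivatives of the cutoff are $O(e^{-t})$. Letting $t\to\infty$, we obtain
\begin{equation}\label{green}
u(z)=\int G(z,\cdot)\,dm-\int G(z,\cdot)\left(e^{2u}-1-2u\right)d\alpha .
\end{equation}

\subsection{Comparison with the Schwarzian derivative}

Let $\varphi$ be the Schwarzian derivative of $f^{-1}$. Then $s=|\varphi|H^2$, and direct differentiation gives the classical identity
\begin{equation}\label{Hzz}
H_{zz}=-\tfrac12\varphi H .
\end{equation}

Fix $p\in M$, and consider the smooth function $v=\log(H/h_p)\ge0$ on $D_p$. It satisfies
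\begin{equation}\label{veq}
h_p^2\Delta v=1-e^{-2v}.
\end{equation}
Since $(h_p)_{zz}=0$, identity \eqref{Hzz} becomes $-\varphi/2=v_{zz}+2v_z(h_p)_z/h_p+v_z^2$. The right side is the $(2,0)$ part of $\operatorname{Hess}v+dv\otimes dv$ in the hyperbolic metric of $D_p$. Let $\nu$ be a complex number of modulus one, and let the subscripts $1$ and $2$ denote covariant derivatives along the hyperbolic unit vectors $h_p\nu$ and $ih_p\nu$. Then $h_p^2\re(\varphi\nu^2)=-\frac12(v_{11}-v_{22}+v_1^2-v_2^2)$. Eliminating $v_{22}$ by \eqref{veq}, we get
\begin{equation}\label{leafeq}
h_p^2\re(\varphi\nu^2)=-v_{11}+\tfrac12\left(1-e^{-2v}\right)-\tfrac12\left(v_1^2-v_2^2\right).
\end{equation}

\begin{lemma}\label{sleu}
We have $H|\nabla u|+s\lesssim u$ in $\Om$. In particular, $u(w)\simeq u(z)$ when $d(z,w)\le2$.
\end{lemma}

\begin{proof}
Fix $z$ and take $p=P(z)$ above. Then $v\ge u$ with equality at $z$, so $\nabla v(z)=\nabla u(z)$. The right side of \eqref{veq} lies between $0$ and $2v$. By Harnack's inequality, $v\lesssim u(z)$ on the unit ball about $z$ in the metric of $D_p$. Interior elliptic estimates for \eqref{veq} then bound the first and second covariant derivatives of $v$ at $z$ by a constant times $u(z)$. The lemma follows from \eqref{leafeq}, because $u\le\log4$ and $H(z)\le4h_p(z)$.
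\end{proof}

For the opposite estimate we have to produce a large inscribed disk.

\begin{lemma}\label{ules}
For every $0<\gamma<1$ there is a constant $C_\gamma$ such that
\[
u(z)\le C_\gamma\sup_{w\in\Om}e^{-\gamma d(z,w)}s(w),\qquad z\in\Om .
\]
\end{lemma}

\begin{proof}
Denote the supremum by $\eta$. If $\eta=0$, then $\Om$ is a disk and $u=0$. Since $u\le\log4$, we may assume that $\eta$ is positive and small in terms of $\gamma$. Choose $f$ with $f(0)=z$. Then $|S_f(\zeta)|\le4\eta(1-|\zeta|)^{-2-\gamma}$.

Let $y$ solve $y''+\frac12S_fy=0$ with $y(0)=1$ and $y'(0)=0$. From
\[
y(\zeta)=1-\frac12\int_0^\zeta(\zeta-\xi)S_f(\xi)y(\xi)\,d\xi
\]
we get
\[
|y(\zeta)-1|\le\frac{2\eta}{\gamma}(1-|\zeta|)^{-\gamma}\max_{[0,\zeta]}|y| .
\]
On the disk $|\zeta|\le1-\eta$, the factor in front of the maximum is at most $2\eta^{1-\gamma}/\gamma\le1/4$. So on this disk $|y-1|\le1/3$ and $|y^{-2}-1|\le C_\gamma\eta(1-|\zeta|)^{-\gamma}$. Hence the function $F(\zeta)=\int_0^\zeta y^{-2}$ satisfies $|F(\zeta)-\zeta|\le C_\gamma\eta$ there. By Rouch\'e's theorem its image contains $D(0,1-C_\gamma\eta)$, after increasing $C_\gamma$.

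Since $S_F=S_f$, we have $F=T\circ f$ for a M\"obius map $T$. Thus $T^{-1}(D(0,1-C_\gamma\eta))$ is a round disk contained in $\Om$. As $F'(0)=1$, its hyperbolic density at $z$ is $(1-C_\gamma\eta)^{-1}/H(z)$. Therefore $u(z)\le-\log(1-C_\gamma\eta)$.
\end{proof}

We measure the local size of $m$ by
\[
b(z)=m(B(z,1)).
\]
If a function $\psi\ge0$ changes by at most a bounded factor on balls of radius one, Fubini's theorem gives
\begin{equation}\label{smooth}
\int\psi\,dm\simeq\int\psi\,b\,d\alpha .
\end{equation}

\begin{proposition}\label{three}
For $1<k<\infty$ we have $\|b\|_k\simeq\|u\|_k\simeq\|s\|_k$, with constants depending only on $k$. If one of the functions $b$, $u$, $s$ tends to zero at $\G$, so do the other two.
\end{proposition}

\begin{proof}
Test \eqref{pde} against a cutoff which equals one on $B(z,1)$ and is supported in $B(z,2)$. With Lemma \ref{sleu} this gives $b\lesssim u$. On the other hand, \eqref{green} shows that $u\le\int G\,dm$. We average this inequality over $B(z,1)$, which removes the singularity of $G$. By Lemma \ref{sleu} and \eqref{smooth} we arrive at
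\begin{equation}\label{bu}
b(z)\lesssim u(z)\lesssim\int e^{-2d(z,w)}b(w)\,d\alpha(w).
\end{equation}
By (b), $\|b\|_k\simeq\|u\|_k$.

Lemma \ref{sleu} gives $\|s\|_k\lesssim\|u\|_k$. For the converse choose $\gamma\in(1/k,1)$. Lemma \ref{ules} and (c) give
\[
u(z)^k\le C_k\int e^{-k\gamma d(z,w)}s(w)^k\,d\alpha(w),
\]
and we integrate in $z$ using (b). All three functions are bounded, so the last assertion follows from \eqref{bu} and Lemmas \ref{sleu} and \ref{ules}.
\end{proof}

\section{Characterization of Weil--Petersson curves}\label{sec:main}

It remains to relate the energy \eqref{energy} to the measure $m$. The first step is to write the kernel as an integral along a leaf. For $Y\ge0$ set
\begin{equation}\label{gdef}
g(Y)=\frac1\pi\int_0^1\frac{x^2\,dx}{x^2+Y^2}=\frac1\pi\left(1-Y\arccot Y\right),
\end{equation}
so that $g(Y)\simeq(1+Y)^{-2}$. For $p,q\in M_2$ and $z\in\ell_p$, let $t=\log(|z-p^+|/|z-p^-|)$ and define
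\begin{equation}\label{Ydef}
Y(z,q)=\frac{e^{t}\,|p^--q^+|\,|p^--q^-|+e^{-t}\,|p^+-q^+|\,|p^+-q^-|}{|p^+-p^-|\,|q^+-q^-|}.
\end{equation}
This is a M\"obius invariant of the five points $z$, $p^\pm$, $q^\pm$, and it does not depend on the labeling of either pair.

\begin{lemma}\label{kernel}
For $p,q\in M_2$ we have
\begin{equation}\label{Kint}
\int g(Y(z,q))\,dm_p(z)=\frac2\pi\,\K(\sigma(p,q)).
\end{equation}
Moreover, for $z\in\ell_p$,
\begin{equation}\label{YX}
1+Y(z,q)\simeq X(z,q):=\frac{\big(h(z)+|z-q^+|\big)\big(h(z)+|z-q^-|\big)}{h(z)\,|q^+-q^-|}.
\end{equation}
\end{lemma}

\begin{proof}
Recall that $dm_p=dt$. If $\sigma=0$, then $Y$ tends to zero at one end of $\ell_p$, and both sides of \eqref{Kint} are infinite. Otherwise $Y=\sqrt\sigma\cosh(t-t_0)$ for some $t_0$. Taking $\tanh t$ as a new variable, we find
\[
\int_\R\frac{x^2\,dt}{x^2+\sigma\cosh^2t}=\frac{2x}{\sqrt{x^2+\sigma}}\,\arsinh\frac x{\sqrt\sigma}.
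\]
An integration by parts shows that the integral of the right side over $0<x<1$ is $2\K(\sigma)$. This proves \eqref{Kint}.

For \eqref{YX} we may assume $|z-p^+|\le|z-p^-|$. Write $h=h(z)$ and $\lambda=|p^+-p^-|$. By \eqref{hdist} we have $h\le|z-p^+|\le2h$, $h\le\lambda$, and $e^t\simeq h/\lambda$. For $x\in\C$ put
\[
a_1(x)=|p^+-x|,\qquad a_2(x)=\frac h\lambda\,|p^--x| .
\]
The triangle inequality gives $h\le a_1+a_2\le h+2a_1$, and hence $a_1(x)+a_2(x)\simeq h+|z-x|$. We substitute this in the definition of $X$ and expand the product. The terms $a_1(q^+)a_1(q^-)$ and $a_2(q^+)a_2(q^-)$ together contribute a quantity comparable to $Y$. The two mixed terms contribute $|Z_1|+|Z_2|$, where
\[
Z_1=\frac{(p^+-q^+)(p^--q^-)}{(p^+-p^-)(q^+-q^-)},\qquad Z_2=\frac{(p^+-q^-)(p^--q^+)}{(p^+-p^-)(q^+-q^-)} .
\]
Since $Z_1-Z_2=1$ and $4|Z_1Z_2|=\sigma\le Y^2$, we have $1\le|Z_1|+|Z_2|\le\sqrt{1+\sigma}\le1+Y$. This proves \eqref{YX}.
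\end{proof}

We can now answer Problem A.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every bounded simply connected domain $\Om$ satisfies
\begin{equation}\label{mainineq}
C^{-1}\|s\|_2^2\le E(\Om)\le C\|s\|_2^2 .
\end{equation}
If $\G=\partial\Om$ is a Jordan curve, then $\G$ is Weil--Petersson if and only if
\[
\int_M\int_M\log\left(1+\frac1{\sigma(p,q)}\right)d\theta(p)\,d\theta(q)<\infty .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{three}, estimate \eqref{mainineq} amounts to $E(\Om)\simeq\|b\|_2^2$. Lemma \ref{kernel} gives
\begin{equation}\label{EX}
E(\Om)\simeq\int_\Om\int_MX(z,q)^{-2}\,d\theta(q)\,dm(z).
\end{equation}

We start with the lower bound. Suppose that $\ell_q$ meets $B(z,2)$ at a point $w$. By (a), $h(z)\simeq h(w)$ and $|z-w|\lesssim h(w)\le|w-q^\pm|$. Then \eqref{hleaf} shows that $X(z,q)\lesssim1$. In view of \eqref{leafball}, it follows that $X(z,q)^{-2}\gtrsim m_q(B(z,2))$ for every $q\in M_2$. Hence
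\[
E(\Om)\gtrsim\int m(B(z,2))\,dm(z)\gtrsim\iint\alpha\big(B(z,1)\cap B(w,1)\big)\,dm(z)\,dm(w)=\|b\|_2^2 .
\]

For the upper bound we introduce the symmetric kernel
\[
N(z,w)=\frac{h(z)^2h(w)^2}{\big(h(z)+h(w)+|z-w|\big)^4},
\]
and we claim that
\begin{equation}\label{XN}
X(z,q)^{-2}\lesssim\int N(z,w)\,dm_q(w).
\end{equation}
Assume $|z-q^+|\le|z-q^-|$. Put $L=h(z)+|z-q^+|$, $\lambda=|q^+-q^-|$ and $t=\min(L,\lambda)$. Since $h(z)+|z-q^-|\ge\max(L,\lambda/2)$, we have
\[
X(z,q)\gtrsim\frac{L\max(L,\lambda)}{h(z)\lambda}=\frac{L^2}{h(z)\,t}.
\]
On the arc $\ell_q(q^+,t)$ we have $h(w)\simeq t$ and $h(z)+h(w)+|z-w|\le2L$. So $N(z,w)\gtrsim h(z)^2t^2/L^4$ there, and \eqref{XN} follows from \eqref{subarc}.

By (a), $N$ changes by a bounded factor when either variable moves a hyperbolic distance of at most one. So \eqref{EX}, \eqref{XN} and two applications of \eqref{smooth} give
\[
E(\Om)\lesssim\iint N(z,w)\,b(z)\,b(w)\,d\alpha(z)\,d\alpha(w).
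\]
Since $d\alpha\le h^{-2}dA$, we have
\[
\int N(z,w)\,h(w)\,d\alpha(w)\le h(z)^2\int_\C\frac{dA(w)}{(h(z)+|z-w|)^3}=\pi h(z).
\]
By Schur's test $N$ is bounded on $L^2(d\alpha)$, and therefore $E(\Om)\lesssim\|b\|_2^2$.

Finally, let $\G$ be a Jordan curve. The double integral in the statement is comparable to $E(\Om)$, so it is finite if and only if $\|s\|_2<\infty$. In that case $s$ tends to zero at $\G$ by (c). Gehring and Pommerenke \cite{gp} proved that if $f(\D)$ is a Jordan domain and $\limsup_{|\zeta|\to1}(1-|\zeta|^2)^2|S_f(\zeta)|<2$, then $f(\D)$ is a quasidisk. So $\G$ is automatically a quasicircle, and the proof is complete.
\end{proof}

\begin{rmk}
The Weil--Petersson class is M\"obius invariant. After an inversion, the theorem therefore applies to the exterior of $\G$, with all round disks of the sphere admitted. Thus the two medial axes of a Jordan curve have finite energy simultaneously.
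\end{rmk}

\begin{rmk}
Suppose that $M$ is an interval of the real line. Then $p^+=p-r\dot r+ir\sqrt{1-\dot r^2}$ and $p^-=\overline{p^+}$. One finds $\sigma(p,q)=\sinh^2\rho(p^+,q^+)$, where $\rho$ is the hyperbolic distance of the upper half-plane. So a Jordan curve with this axis is Weil--Petersson exactly when its radius function satisfies
\[
\int_M\int_M\log\coth\rho(p^+,q^+)\,\frac{\sqrt{1-\dot r(p)^2}}{r(p)}\,\frac{\sqrt{1-\dot r(q)^2}}{r(q)}\,dp\,dq<\infty .
\]
Finite length $\theta(M)$ is not enough. For the union of two disks whose boundaries cross, $\theta(M)$ is finite and positive. But all the medial disks pass through the two corners, so $\sigma\equiv0$ and the energy is infinite.
\end{rmk}

In applications a shape is often simplified by deleting branches of its axis. Let us call a simply connected domain $\widetilde\Om\subset\Om$ a \emph{pruning} of $\Om$ if every medial disk of $\widetilde\Om$ is a medial disk of $\Om$. Let $\tilde s$ be the function $s$ of $\widetilde\Om$.

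\begin{corol}\label{prune}
If $\widetilde\Om$ is a pruning of $\Om$, then $E(\widetilde\Om)\le E(\Om)$ and $\|\tilde s\|_2\lesssim\|s\|_2$. In particular, if $\partial\Om$ is Weil--Petersson and $\partial\widetilde\Om$ is a Jordan curve, then $\partial\widetilde\Om$ is Weil--Petersson.
\end{corol}

\begin{proof}
The axis $\widetilde M$ of $\widetilde\Om$ is a subset of $M$ with the same radius function. So the quantities \eqref{contact} and \eqref{theta} of the two domains agree $\Hone$-almost everywhere on $\widetilde M$. Since $\K>0$, the energy does not increase. Now apply Theorem \ref{main}.
\end{proof}

Next we treat other exponents. Following the idea of the $\lambda$-medial axis of Chazal and Lieutier \cite{cl}, at scale $t$ we keep only the disks whose contact points are at least $t$ apart. For $x\in\C$ and $t>0$ set
\[
\Theta(x,t)=\theta\big(\{p\in M_2:\ |p^+-p^-|\ge t,\ \dist(x,\Pi(p))\le t\}\big).
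\]
We call a quasicircle \emph{$k$-integrable} if $\|s\|_k<\infty$, cf.\ \cite{guo}. A Jordan curve is \emph{asymptotically conformal} if and only if $s$ tends to zero at $\G$, see \cite{bp}.

\begin{theorem}\label{Lk}
For $1<k<\infty$ we have, with constants depending only on $k$,
\[
\|s\|_k^k\simeq\int_0^\infty\int_\C\Theta(x,t)^k\,\frac{dA(x)\,dt}{t^3}.
\]
A Jordan curve is $k$-integrable if and only if this integral is finite. It is asymptotically conformal if and only if $\sup_x\Theta(x,t)\to0$ as $t\to0$.
\end{theorem}

\begin{proof}
Write $d\omega=t^{-3}dA(x)\,dt$. Fix a large absolute constant $C_0$, and write $z\sim(x,t)$ if $|z-x|\le C_0t$ and $t/C_0\le h(z)\le C_0t$. Then
\begin{equation}\label{overlap}
\alpha\{z:z\sim(x,t)\}\lesssim1,\qquad\omega\{(x,t):z\sim(x,t)\}\lesssim1 .
\end{equation}
If $p$ is counted in $\Theta(x,t)$, then \eqref{subarc} shows that $m_p$ gives mass at least $1/2$ to the set $\{|z-x|\le2t,\ t/8\le h\le t/2\}$. By (a) and Fubini's theorem,
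\begin{equation}\label{Tb}
\Theta(x,t)\lesssim\int_{\{z:\,z\sim(x,t)\}}b\,d\alpha .
\end{equation}

Conversely, suppose that $\ell_p$ meets $B(z,1)$. By (a) and \eqref{hdist}, $p$ has a contact point $a$ with $|a-z|\lesssim h(z)$. Also $|p^+-p^-|\ge2t_0$, where $t_0$ is a small fixed multiple of $h(z)$. So $p$ is counted in $\Theta(x,t)$ whenever $t_0\le t\le2t_0$ and $|x-a|\le t_0$. These pairs satisfy $z\sim(x,t)$, and they form a set of $\omega$-measure $3\pi/8$. With \eqref{leafball} we obtain
\begin{equation}\label{bT}
b(z)\lesssim\theta\big(\{p:\ell_p\cap B(z,1)\ne\emptyset\}\big)\lesssim\int_{\{(x,t):\,z\sim(x,t)\}}\Theta\,d\omega .
\end{equation}

By H\"older's inequality and \eqref{overlap}, the estimates \eqref{Tb} and \eqref{bT} imply $\int\Theta^kd\omega\simeq\|b\|_k^k$. They also show that $\sup_x\Theta(x,t)\to0$ if and only if $b$ tends to zero at $\G$. The theorem now follows from Proposition \ref{three}. As in the proof of Theorem \ref{main}, a Jordan curve with $\|s\|_k<\infty$ is automatically a quasicircle.
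\end{proof}

Our argument makes no attempt to optimize constants, and it treats one domain at a time. We leave two questions open.

\begin{problem}{1}
What are the best constants in \eqref{mainineq}?
\end{problem}

\begin{problem}{2}
Can the Weil--Petersson distance between two shapes be estimated by an energy of the difference of their measures $\theta$?
\end{problem}

\section{Nearly circular limit}\label{sec:limit}

Theorem \ref{main} holds for any kernel comparable to $\K$. In this section we show that the particular kernel $\K$ makes \eqref{mainineq} an asymptotic identity. We assume throughout that $\|s\|_2<\infty$ and that
\[
\e:=\sup_\Om s\le\frac1{32}.
\]
Note that $\e\lesssim\|s\|_2$ by (c). From Lemma \ref{ules}, Proposition \ref{three} and \eqref{smooth} we have
\begin{equation}\label{apriori}
u\lesssim\e,\qquad\|u\|_2^2+\|b\|_2^2+\int u\,dm\lesssim\|s\|_2^2 .
\end{equation}
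We will compare both $\|s\|_2^2$ and $E(\Om)$ with the Green energy of $m$.

\subsection{The Green energy and the Schwarzian}

\begin{lemma}\label{greenS}
We have
\[
\iint G\,dm\,dm=\big(2+O(\e)\big)\|s\|_2^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{green} and \eqref{apriori}, $\int G(z,\cdot)\,dm\lesssim\e$ for all $z$. Integrating \eqref{green} against $m$, we get
\begin{equation}\label{step1}
\iint G\,dm\,dm=\int u\,dm+O\big(\e\|u\|_2^2\big).
\end{equation}

Let $\nu=in$ be a Euclidean unit tangent to the leaves, and set
\[
J=\int H^2\re(\varphi\nu^2)\,dm .
\]
This integral converges absolutely because $s\lesssim u$. We compute it in two ways.

First we integrate along the leaves. On $\ell_p$, the function $v=\log(H/h_p)$ agrees with $u$ to first order. Since $\ell_p$ is a geodesic of $D_p$, the term $v_{11}$ in \eqref{leafeq} is the second derivative of $u$ with respect to the arclength parameter $t$. By Lemma \ref{sleu} and \eqref{apriori}, equation \eqref{leafeq} takes the form
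\[
H^2\re(\varphi\nu^2)=-\frac{d^2u}{dt^2}+\big(1+O(\e)\big)u\qquad\text{on }\ell_p .
\]
For $\theta$-almost every $p$, the function $u$ is integrable on $\ell_p$. Then so are $du/dt$ and $d^2u/dt^2$, and the integral of the latter vanishes. Hence
\begin{equation}\label{step2}
J=\big(1+O(\e)\big)\int u\,dm .
\end{equation}

Second, we integrate over $\Om$. By \eqref{hess}, $h_{zz}=-\frac14\beta\bar\nu^2$. Differentiating $h=He^{-u}$ twice and using \eqref{Hzz}, we find that almost everywhere
\[
\frac{\beta\bar\nu^2}{4h}=\frac\varphi2+H^{-2}\big(H^2u_z\big)_z-u_z^2 .
\]
Let $\chi_j$ be Lipschitz cutoffs with hyperbolic gradient at most one, equal to one on $B(z_0,j)$ and vanishing outside $B(z_0,j+1)$. Multiply the last identity by $4\chi_j\bar\varphi H^2$ and integrate with respect to $dA$. Since $\bar\varphi$ is antiholomorphic, an integration by parts bounds the contribution of the middle term by a constant times $\int_{\Om\setminus B(z_0,j)}su\,d\alpha$, which tends to zero. Recall that $dm=\beta h^{-1}dA$. Taking real parts and letting $j\to\infty$, we obtain
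\begin{equation}\label{step3}
J=2\|s\|_2^2+O\left(\int su^2\,d\alpha\right)=\big(2+O(\e)\big)\|s\|_2^2 .
\end{equation}
The lemma follows from \eqref{apriori}--\eqref{step3}.
\end{proof}

\subsection{The Green energy and the medial axis}

In the unit disk, the functions $g$ and $Y$ of Section \ref{sec:main} have a simple meaning. If $\ell$ is a hyperbolic geodesic of $\D$ with arclength measure $m_\ell$, then
\begin{equation}\label{model1}
\int G_\D(z,w)\,dm_\ell(w)=g\big(\sinh d(z,\ell)\big).
\end{equation}
Indeed, $((1+Y^2)g')'=2g$ and $g'(0)=-1/2$. So the right side, like the left side, is a bounded solution of $(-H^2\Delta+2)\psi=m_\ell$, and such a solution is unique.

Moreover, suppose that $\ell$ has endpoints $q^\pm$, and that $z$ lies on a geodesic with endpoints $p^\pm$ which does not cross $\ell$ transversally. Then the expression \eqref{Ydef} is
\begin{equation}\label{model2}
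Y=\sinh d(z,\ell).
\end{equation}
To see this, pass to the upper half-plane with $p^+=0$, $p^-=\infty$ and $z=iy$. If $q^+q^->0$, both sides equal $(y^2+q^+q^-)/(y|q^+-q^-|)$. The cases with common endpoints follow by continuity.

The next lemma says that these two identities remain approximately true in $\Om$.

\begin{lemma}\label{approx}
There is a function $\eta(\e)$, independent of $\Om$ and tending to zero with $\e$, such that for all $p,q\in M_2$ and $z\in\ell_p$,
\[
\left|\int G(z,w)\,dm_q(w)-g(Y(z,q))\right|\le\eta(\e)\,e^{-\frac54d(z,\ell_q)} .
\]
\end{lemma}

\begin{proof}
Choose $f$ with $f(0)=z$, and compose it with a M\"obius map to get $F$ with $F(0)=F''(0)=0$ and $F'(0)=1$. The function $A=F''/F'$ satisfies $A'=S_f+\frac12A^2$, and $|S_f|\le4\e(1-|\zeta|)^{-2}$. Since $4\e+32\e^2<8\e$, a continuity argument along each radius gives $|A|\le8\e/(1-|\zeta|)$. Consequently
\begin{equation}\label{Fest}
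|\log F'(\zeta)|\le8\e\log\frac1{1-|\zeta|},\qquad|F(\zeta)-\zeta|\le\frac{8\e}{1-8\e}\le\frac13 .
\end{equation}
In particular $F(\D)$ is bounded. Medial disks, leaves, the measures $m_q$ and the functions $u$, $G$, $Y$ are all preserved by M\"obius maps. We may therefore assume that $\Om=F(\D)$ and $z=0$. By \eqref{Fest},
\begin{equation}\label{hd}
e^{-\frac54d(0,w)}\lesssim h(w)\lesssim e^{-\frac34d(0,w)},\qquad w\in\Om .
\end{equation}
Parametrize $\ell_q$ as $w(t)$, where $t=\log(|w-q^+|/|w-q^-|)$. Then $h(w(t))\le|q^+-q^-|e^{-|t|}$ by \eqref{hleaf}, and so
\begin{equation}\label{tail}
e^{-d(0,w(t))}\lesssim e^{-\frac45|t|}.
\end{equation}

Put $\delta=d(0,\ell_q)$. We first show that both terms in the lemma are $O(e^{-3\delta/2})$ when $\delta$ is large. For the first term this follows from $G(0,w(t))\lesssim e^{-3\delta/2}e^{-d(0,w(t))/2}$ and \eqref{tail}. For the second, \eqref{hleaf} and \eqref{hd} give
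\[
|q^+-q^-|\le4h(w(0))\lesssim e^{-3\delta/4}.
\]
We also have $|p^\pm|\simeq1$ and $|p^+-p^-|\simeq1$. So for large $\delta$, one of the points $p^\pm$ is at a distance $\gtrsim1$ from both $q^+$ and $q^-$. Hence $Y\gtrsim|q^+-q^-|^{-1}$ and $g(Y)\lesssim e^{-3\delta/2}$.

It remains to show that the difference tends to zero along any sequence of normalized configurations with $\e\to0$ and $\delta$ bounded. We pass to subsequences freely. By \eqref{Fest}, $F$ converges uniformly to the identity. The leaves $\ell_q$ contain points converging to some $w_*\in\D$. At these points $h_q=e^{-u}H$ converges to $(1-|w_*|^2)/2$. Therefore $D_q$ converges to a disk contained in $\D$ which has the same hyperbolic density as $\D$ at $w_*$. By the Schwarz lemma this disk is $\D$. So $\ell_q$ converges, together with its endpoints, to a geodesic $\ell$ of $\D$ through $w_*$.

In the same way $\ell_p$ converges to a geodesic through $0$. Two leaves are either equal or disjoint, so the limits do not cross transversally. By \eqref{model2}, $Y\to\sinh d(0,\ell)$.

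Finally, the functions $G(0,w(t))$ converge almost everywhere to the corresponding function for $\D$ and $\ell$. By \eqref{tail} they decay exponentially in $|t|$, uniformly along the sequence. On bounded intervals of $t$ they are uniformly square integrable, because $G(0,w)\lesssim1+|\log|w||$. Their integrals thus converge to the left side of \eqref{model1} at $z=0$, which is also the limit of $g(Y)$.
\end{proof}

\begin{theorem}\label{limit}
As $\e=\sup_\Om s$ tends to zero,
\[
E(\Om)=\left(\frac4\pi+o(1)\right)\|s\|_2^2 ,
\]
uniformly over all bounded simply connected domains with $\|s\|_2<\infty$.
\end{theorem}

\begin{proof}
Since $h\le H$, a subarc of $\ell_q$ of $m_q$-measure one has hyperbolic diameter at most one. Therefore
\[
e^{-\frac54d(z,\ell_q)}\lesssim\int e^{-\frac54d(z,w)}\,dm_q(w).
\]
We integrate the estimate of Lemma \ref{approx} with respect to $dm(z)\,d\theta(q)$. By \eqref{Kint}, the integral of $g(Y)$ is $\frac\pi2E(\Om)$. Using \eqref{smooth}, (b) and \eqref{apriori}, we obtain
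\[
\left|\iint G\,dm\,dm-\frac\pi2E(\Om)\right|\lesssim\eta(\e)\iint e^{-\frac54d}\,dm\,dm\lesssim\eta(\e)\|s\|_2^2 .
\]
The theorem now follows from Lemma \ref{greenS}.
\end{proof}

\begin{rmk}
The Loewner energy $I^L(\G)$ is $1/\pi$ times the universal Liouville action \cite{wang}. The latter is a real analytic function of $S_f$ whose quadratic term at the circle is given by the Weil--Petersson metric \cite{tt}. In our normalization this reads $I^L(\G)=(4/\pi+o(1))\|s\|_2^2$ as $\|s\|_2\to0$. For example, if $f(\zeta)=\zeta+a\zeta^{n+1}$, both sides are $2(n^3-n)|a|^2$ to leading order. Theorem \ref{limit} therefore gives
\[
E(\Om)=\big(1+o(1)\big)\,I^L(\G)
\]
as $\G$ tends to a circle in the Weil--Petersson topology. This is the reason for the factor $4/\pi^2$ in \eqref{energy}.
\end{rmk}

\end{document}
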